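\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Weak solutions to 3D Ericksen--Leslie equations]
{Stochastic Ericksen--Leslie equations in three dimensions: Martingale weak solution, weak-strong uniqueness}
\author{Claude}
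\date{Autonomous unpublished manuscript}
\keywords{Ericksen--Leslie equations, martingale weak solution, Ginzburg--Landau approximation, concentration-cancellation, weak-strong uniqueness.}
\subjclass[2020]{35Q35, 76A15, 35R60, 35D30}

\begin{document}
\begin{abstract}
Global martingale weak solutions to the 3D Ericksen--Leslie equations with a sphere-valued director are constructed for all initial data of finite energy. General Leslie stresses and multiplicative noise are allowed, and the noise may vanish. The elastic force is written in terms of the molecular field. In this formulation we prove that the Ginzburg--Landau approximation converges, along a subsequence, with no defect measure and without the hemisphere condition of F. Lin and C. Wang \cite{LW}. The elastic energy may concentrate, but only on sets too thin to transmit a force to a viscous fluid. We then prove weak-strong uniqueness in the absence of noise. Whether these solutions also satisfy the weak formulation based on the Ericksen stress is left open.
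\end{abstract}
\maketitle

\section{Introduction}

The Ericksen--Leslie equations \cite{Er,Les} model the flow of a nematic liquid crystal. They couple the Navier--Stokes equations for the velocity to a transported harmonic map flow for the mean orientation of the molecules. We study them with one elastic constant and a random force, in a smooth bounded domain $\D\subset\R^3$:
\begin{equation}\label{EL}
\left\{\begin{array}{l}
\mathrm{d}u+\big(u\cdot\nabla u+\nabla p-\dv(\cA(d)\nabla u+\cB(d)^*\mu)+(\nabla d)^{\top}\mu\big)\dd t=h(u,d)\dd\W,\\
\partial_td+u\cdot\nabla d+\cB(d)\nabla u=\mu,\\
\mu=\Delta d+|\nabla d|^2d,\quad |d|=1,\\
\dv u=0.
\end{array}\right.
\end{equation}
Here $u$ is the velocity, $p$ the pressure, $d$ the director, $\mu$ the molecular field and $\W$ a cylindrical Wiener process. The elastic force $-(\nabla d)^\top\mu$ has components $-\partial_id\cdot\mu$. The initial and boundary conditions are
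\begin{equation}\label{data}
(u,d)|_{t=0}=(u_0,d_0),\qquad (u,d)|_{\partial\D}=(0,d_0).
\end{equation}

The choice $\cA=\mathrm{Id}$, $\cB=0$ gives the simplified system of Lin \cite{Lin}. Under Parodi's relation, the full Leslie stress corresponds to
\begin{equation}\label{Leslie}
\begin{split}
\cA(d)\xi:\xi&=\beta_1(d\cdot\xi^sd)^2+\beta_2|\xi^s|^2+\beta_3|\xi^sd|^2,\\
\cB(d)\xi&=-\xi^ad-\lambda\big(|d|^2\xi^sd-(d\cdot\xi^sd)d\big),
\end{split}
\end{equation}
where $\xi^s,\xi^a$ are the symmetric and antisymmetric parts of the matrix $\xi$; see \cite{WZZ}.

For $h\equiv0$, Lin and Liu \cite{LL,LL2} replaced the third line of \eqref{EL} by the Ginzburg--Landau relation
\begin{equation}\label{GL}
\mu=\Delta d+\ep^{-2}(1-|d|^2)d
\end{equation}
and found global weak solutions for each $\ep>0$. They left open the limit $\ep\to0$, where a defect measure appears in the momentum equation. In two dimensions, global weak solutions were constructed in \cite{LLW,Hong}, and the limit was identified in \cite{Kor,DHW}. In three dimensions, smooth solutions can blow up \cite{HLLW}, and global weak solvability for arbitrary data of finite energy is a long-standing problem \cite{LW0}. The closest result is due to Lin and Wang \cite{LW}, who treated the simplified system when $d_0$ takes values in a closed hemisphere. This condition excludes concentration of energy. It is propagated by a maximum principle which is lost for \eqref{Leslie}. For general data, Lasarzik \cite{Las} obtained measure-valued solutions. With noise, see \cite{BHR} for fixed $\ep$ and \cite{DW} for the limit in two dimensions.

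We pass to the limit $\ep\to0$ in every term of \eqref{EL}, for all data of finite energy. To our knowledge this gives the first global solutions for such data in three dimensions whose equations contain no defect or Young measure, even for the simplified system without noise.

The formulation of the force matters. For a sphere-valued $d\in H^2_{loc}$ one has
\begin{equation}\label{two}
(\nabla d)^\top\mu=\dv\Big(\nabla d\odot\nabla d-\tfrac12|\nabla d|^2\mathrm{Id}\Big),\qquad(\nabla d\odot\nabla d)_{ij}=\partial_id\cdot\partial_jd.
\end{equation}
Both sides make sense in the energy class. We use the left-hand side, which is an integrable function, while \cite{LW} uses the right-hand side. We prove \eqref{two} for our solutions only outside a closed set of finite length, at almost every time. Existence in the stress formulation is therefore not settled here. For $\mu=0$, identity \eqref{two} is the stationarity condition for harmonic maps, which can be lost under weak limits \cite{DLL}.

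A similar structure appears in the treatment of the stochastic Cahn--Hilliard--Navier--Stokes equations by Gao, Qiu and Wang \cite{GQW}. They write the force as the chemical potential times the gradient of the order parameter, and keep this term adjoint to the transport term at each level of approximation. Following \cite{BFH}, they also replace quantities without values at fixed times by their time primitives. Our force has the same form, and we borrow the time primitives for the compactness argument. In \cite{GQW} the force converges because the order parameter is bounded in $L^2_tH^2$. Here both factors of $(\nabla d)^\top\mu$ converge only weakly in $L^2$, and we proceed as follows.

$\bullet$ A cut-off and a fixed point argument give approximate solutions with an exact energy balance. Stochastic compactness reduces the limit to a pathwise question.

$\bullet$ At a typical time, $|\nabla d|^2$ can concentrate only where some local average of $d$ stays away from the sphere. These points form a set of one-dimensional size.

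$\bullet$ An average at scale $r$ is almost constant over times much shorter than $r^{3/2}$. We group the scales into blocks and freeze the concentration set of each block on short time intervals.

$\bullet$ On each interval the time primitives of the force and the stress solve a stationary Stokes-type equation. A logarithmic cut-off and a Hardy inequality for the pressure show that the frozen set carries almost no net force. The errors are summable over the blocks.

\noindent This is a concentration-cancellation argument in the spirit of DiPerna and Majda \cite{DM}. Its mechanism is that curves in $\R^3$ have zero capacity.

Section 2 fixes the notation. Section 3 proves existence in five parts. Section 4 compares our solutions with classical ones and with the stress formulation. Known results are stated in the Appendix, and two time-independent estimates are proved in section 6.

\section{Preliminaries}

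We write $\|\cdot\|_p$ for the norm of $L^p$ in space and $(\cdot,\cdot)$ for the inner product of $L^2(\D)$. The symbols $L^p_tX$, $C_tX$ and $C^\gamma_tX$ refer to the interval $[0,T]$. On $[0,\infty)$ they are understood locally in time. Let $\mathrm H$ and $\mathrm V$ be the closures of the divergence-free fields of class $C_c^\infty(\D)$ in $L^2$ and $H^1$. The Stokes operator $A$ has domain $D(A)=\mathrm V\cap H^2$. This space embeds in $C_0(\D)$, the continuous functions vanishing on $\partial\D$. Let $P_n$ be the projection onto the span of the first $n$ eigenfunctions of $A$. Set
\[
a(d;u,\varphi)=\int_\D\cA(d)\nabla u:\nabla\varphi\dd x,\qquad
\cL_\varphi d=\varphi\cdot\nabla d+\cB(d)\nabla\varphi .
\]
The elastic energy densities and the total energy are
\[
e_0(d)=\tfrac12|\nabla d|^2,\qquad e_\ep(d)=e_0(d)+\frac{(1-|d|^2)^2}{4\ep^2},\qquad
\mathcal E_\ep=\tfrac12\|u\|_2^2+\int_\D e_\ep(d)\dd x .
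\]

For $S\subset\R^3$ let $N_s(S)=\{x:\dist(x,S)<s\}$. The mean of a function $k$ over a ball $B$ is $\langle k\rangle_B$, and $\Psi_r(x)=r^{-3}\Psi(x/r)$. Fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$ and $\int\eta=1$. Since $\eta$ is nonnegative and smooth, $|\nabla\eta|^2\le C\eta$. For $|d|\le1$ and $r<\dist(x,\partial\D)$ put
\[
q_r(x)=1-|d*\eta_r(x)|^2 .
\]
With $\bar d=d*\eta_r(x)$ we have
\begin{equation}\label{var}
q_r(x)=\int\big(1-|d(y)|^2+|d(y)-\bar d|^2\big)\eta_r(x-y)\dd y .
\end{equation}

A stochastic basis $\mathcal S=(\Omega,\mathcal F,\{\mathcal F_t\}_{t\ge0},\mathbb P,\W)$ consists of a filtered probability space satisfying the usual conditions and a cylindrical $\mathcal F_t$-Wiener process on a separable Hilbert space $\mathfrak U$. The paths of $\W$ are continuous in a larger Hilbert space $\mathfrak U_0$, into which $\mathfrak U$ has a Hilbert--Schmidt embedding. The space of Hilbert--Schmidt operators from $\mathfrak U$ to $X$ is $L_2(\mathfrak U;X)$.

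\section{The existence of martingale weak solution}

We define solutions of the constrained and the penalized systems together.

\begin{definition}\label{def}
A triple $(\mathcal S,u,d)$ is a global martingale weak solution to \eqref{EL}--\eqref{data} if $u,d$ are progressively measurable and the following hold almost surely.\\
1. The paths $u$ and $d$ are weakly continuous in $\mathrm H$ and $H^1$ respectively, $u\in L^2_t\mathrm V$, and $d(t)-d_0\in H^1_0$.\\
2. $|d|=1$, and the distribution $\mu=\Delta d+|\nabla d|^2d$ belongs to $L^2_tL^2$.\\
3. With $M(t)=\int_0^th(u,d)\dd\W$, for all $t\ge0$ and $\varphi\in D(A)$,
\begin{align}
&(u(t)-M(t),\varphi)+\int_0^t\big[a(d;u,\varphi)+(u\cdot\nabla u,\varphi)+(\mu,\cL_\varphi d)\big]\dd s=(u_0,\varphi),\label{mom}\\
&d(t)+\int_0^t\cL_ud\dd s=d_0+\int_0^t\mu\dd s\quad\text{in }L^{3/2}(\D).\label{dir}
\end{align}
4. For all $t\ge0$,
\begin{equation}\label{en}
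\mathcal E_0(t)+\int_0^t\big[a(d;u,u)+\|\mu\|_2^2\big]\dd s\le X(t),
\end{equation}
where
\[
X(t)=\tfrac12\|u_0\|_2^2+\tfrac12\|\nabla d_0\|_2^2+\tfrac12\int_0^t\|h(u,d)\|^2_{L_2(\mathfrak U;\mathrm H)}\dd s+\int_0^t(u,h(u,d)\dd\W).
\]
An $\ep$-solution is defined in the same way, with $|d|\le1$, with $\mu$ given by \eqref{GL}, and with $\mathcal E_\ep$ in place of $\mathcal E_0$.
\end{definition}

Our assumptions on the coefficients are:\\
${\bf A}_1$. The map $h:\mathrm H\times L^2\to L_2(\mathfrak U;\mathrm H)$ is Lipschitz.\\
${\bf A}_2$. The symmetric linear map $\cA(d)$ on $\R^{3\times3}$ is smooth in $d\in\R^3$. For some $\nu>0$ we have $\cA(d)\xi:\xi\ge\nu|\xi^s|^2$ whenever $|d|\le1$ and $\operatorname{tr}\xi=0$.\\
${\bf A}_3$. The linear map $\cB(d):\R^{3\times3}\to\R^3$ is smooth and compactly supported in $d\in\R^3$, and $d\cdot\cB(d)\xi=0$ for all $d,\xi$.

\begin{remark}
System \eqref{EL} involves only the values of $\cA,\cB$ on the unit sphere $\mathbb S^2$. Coefficients with the above properties on $\mathbb S^2$ can be extended radially and interpolated with $(\mathrm{Id},0)$. Thus \eqref{Leslie} is covered whenever its viscous dissipation is coercive. Note also that $a(d;u,u)\ge\frac\nu2\|\nabla u\|_2^2$ for $u\in\mathrm V$.
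\end{remark}

\begin{theorem}\label{main}
Assume ${\bf A}_1$--${\bf A}_3$, and let $u_0\in\mathrm H$ and $d_0\in H^1(\D;\mathbb S^2)$. Then \eqref{EL}--\eqref{data} has a global martingale weak solution in the sense of Definition \ref{def}.

More precisely, $\ep$-solutions exist for all $\ep>0$. Every sequence of $\ep_n$-solutions with $\ep_n\to0$ has a subsequence converging in law in $L^2_t\mathrm H\times C_tL^2$ to a global martingale weak solution. If $h\equiv0$, the same holds with deterministic solutions and strong convergence in this space.
\end{theorem}

Parts 1--3 construct the approximations and extract limits. Part 4, the main step, treats the elastic force. Part 5 concludes.

\medskip
{\bf Part 1. The approximate solutions.}

Fix $\ep,n,T,R$. Given a continuous path $v$ in $P_n\mathrm H$ with $\|v\|_2\le R$, consider
\[
\partial_td-\Delta d=-\cL_vd+\ep^{-2}(1-|d|^2)_+d
\]
with initial and boundary value $d_0$. The right-hand side is globally Lipschitz from $H^1$ to $L^2$. Let $d^*$ be the harmonic extension of $d_0|_{\partial\D}$. Maximal $L^2$-regularity and the contraction principle give a unique solution $d=d[v]$ with
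\[
d-d^*\in C_tH^1_0\cap L^2_tH^2,\qquad\partial_td\in L^2_tL^2 .
\]
Test the equation with $(1-|d|^{-1})_+d$, the gradient of the convex function $\frac12(|d|-1)_+^2$. By ${\bf A}_3$ and $\dv v=0$ we get $|d|\le1$. Let $\mu[v]$ be given by \eqref{GL}. Testing with $-\Delta d$ bounds $d[v]$ in $C_tH^1$ and $\mu[v]$ in $L^2_tL^2$ in terms of $\ep,n,T,R$. The same test for a difference gives, for $t\le T$,
\begin{equation}\label{lip}
\sup_{s\le t}\|d[v]-d[v']\|_{H^1}^2+\int_0^t\|\mu[v]-\mu[v']\|_2^2\dd s\le C\int_0^t\|v-v'\|_2^2\dd s .
\end{equation}

Let $\pi_R$ be the radial retraction of $P_n\mathrm H$ onto its ball of radius $R$. For an adapted continuous process $u$ put $v=\pi_Ru$, and define $\Phi u$ in $P_n\mathrm H$ by
\begin{align*}
(\Phi u(t),\varphi)={}&(u_0,\varphi)+\int_0^t(\varphi,h(v,d[v])\dd\W)\\
&-\int_0^t\big[a(d[v];v,\varphi)+(v\cdot\nabla v,\varphi)+(\mu[v],\cL_\varphi d[v])\big]\dd s
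\end{align*}
for $\varphi\in P_n\mathrm H$. By \eqref{lip}, ${\bf A}_1$ and Doob's inequality,
\[
\mathbb E\sup_{s\le t}\|\Phi u-\Phi u'\|_2^2\le C\int_0^t\mathbb E\|u-u'\|_2^2\dd s .
\]
Hence an iterate of $\Phi$ is a contraction, and $\Phi$ has a unique fixed point $u$.

Until $\|u\|_2$ reaches $R$, the pair $(u,d[u])$ satisfies \eqref{dir}, and it satisfies \eqref{mom} for $\varphi\in P_n\mathrm H$. Moreover
\[
\frac{\mathrm d}{\mathrm dt}\int_\D e_\ep(d)\dd x=-(\mu,\partial_td)=-\|\mu\|_2^2+(\mu,\cL_ud).
\]
The last term cancels with the corresponding term in It\^o's formula for $\frac12\|u\|_2^2$. So \eqref{en} holds up to this exit time, with $\mathcal E_\ep$ and with $P_nh$ in place of $h$. The bound of Part 2, applied to the stopped process, is independent of $R$. Letting $R\to\infty$ and $T\to\infty$ and using uniqueness, we obtain a global solution. We call it the $(\ep,n)$-approximation, and we use $P_nh$ in its processes $M$ and $X$.

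\medskip
{\bf Part 2. The a priori estimates.}

Consider an $(\ep,n)$-approximation or any $\ep$-solution. By \eqref{en}, the continuous process $X$ dominates $\frac12\|u\|_2^2$. By ${\bf A}_1$ and $|d|\le1$, its drift and its diffusion coefficient are bounded by $C(1+X)$. Stopping $X$ at a large level and applying the Burkholder--Davis--Gundy and Gronwall inequalities, we find $\mathbb E\sup_{t\le T}X^p\le C$ for all $p\ge2$. Consequently
\[
\mathbb E\|M(t)-M(s)\|_2^p\le C|t-s|^{p/2}.
\]
Kolmogorov's criterion now shows that
\begin{equation}\label{Z}
Z(T):=\sup_{t\le T}\mathcal E_\ep(t)+\int_0^T\big(\|u\|_{H^1}^2+\|\mu\|_2^2\big)\dd t+\|M\|_{C^{2/5}([0,T];\mathrm H)}
\end{equation}
satisfies $\mathbb EZ(T)\le C(T)$, uniformly in $\ep$ and $n$.

Since $D(A)\subset L^\infty$, equation \eqref{mom} bounds $u$ in $C^{2/5}_tD(A)'$ in terms of $Z(T)$. Likewise \eqref{dir} bounds $\partial_td$ in $L^2_tL^{3/2}$.

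\medskip
{\bf Part 3. The compactness argument.}

We treat two kinds of sequences $(u_n,d_n)$ at once:
\begin{itemize}
\item[(a)] the $(\ep,n)$-approximations with $\ep$ fixed;
\item[(b)] $\ep_n$-solutions with $\ep_n\to0$.
\end{itemize}
As in \cite{GQW}, we represent $\mu_n$ by its primitive $\mathcal V_n(t)=\int_0^t\mu_n\dd s$. By Part 2 and the Aubin--Lions and Arzel\`a--Ascoli theorems, the laws of
\[
\big(u_n,d_n,\mathcal V_n,M_n,\W_n,(Z_n(T))_{T\in\mathbb N}\big)
\]
are tight on the Polish space
\[
(C_tD(A)'\cap L^2_t\mathrm H)\times C_tL^2\times C_tH^{-1}\times C_tH^{-1}\times C_t\mathfrak U_0\times\R^{\mathbb N}.
\]
After passing to a subsequence, Skorokhod's theorem realizes these variables on one probability space so that they converge almost surely. We keep their names. By equality of laws they satisfy the same equations and inequalities, each for its own augmented filtration.

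Since $Z_n(T)$ converges, $\sup_nZ_n(T)<\infty$ almost surely. Thus, almost surely and on each bounded time interval,
\begin{equation}\label{conv}
\begin{gathered}
u_n\to u\ \text{in }L^4_t\mathrm H,\qquad u_n\rightharpoonup u\ \text{in }L^2_t\mathrm V,\qquad d_n\to d\ \text{in }C_tL^2,\\
\mu_n\rightharpoonup\mu:=\partial_t\mathcal V\ \text{in }L^2_tL^2,\qquad
(u_n,d_n)(t)\rightharpoonup(u,d)(t)\ \text{in }\mathrm H\times H^1\text{ for all }t .
\end{gathered}
\end{equation}

\medskip
{\bf Part 4. The convergence of the elastic force.}

The following statement is deterministic. It will be applied to each sample path in case (b).

\begin{proposition}\label{force}
Let $\ep_n\to0$, and let $(u_n,d_n)$ have the path regularity of an $\ep_n$-solution on $[0,T]$, with $|d_n|\le1$. Suppose that \eqref{GL}, \eqref{mom} and \eqref{dir} hold for some paths $M_n$, and that the quantities \eqref{Z} are bounded by a constant $Z$. If $d_n\to d$ in $C_tL^2$ and $\mu_n\rightharpoonup\mu$ in $L^2_tL^2$, then
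\[
\int_0^T(\mu_n,\varphi\cdot\nabla d_n)\dd t\longrightarrow\int_0^T(\mu,\varphi\cdot\nabla d)\dd t\qquad\text{for all }\varphi\in C_0(\D;\R^3).
\]
\end{proposition}

\begin{proof}
The forces $f_n=-(\nabla d_n)^\top\mu_n$ are bounded in $L^2_tL^1$, so we may assume $\varphi\in C_c^\infty(\D)$. Let $Q=\operatorname{supp}\varphi$.

Fix $\alpha\in(0,\frac14]$ and $\Lambda\ge1$, and take $R_0,\zeta,\kappa,R_*$ from Proposition \ref{director}. A third parameter $K$ is large depending on $\alpha,\Lambda$, and $n$ is large depending on all three. Constants $C$ depend only on $Z,T,\D,\varphi,\cA,\cB$. Constants $C_*$ may also depend on $\alpha,\Lambda$, but not on $K$ or $n$. In Steps 1--3 we omit the index $n$.

{\bf Step 1}. Scales and time intervals.

Let $m(t)=\|u(t)\|_{H^1}+\|\mu(t)\|_2$. Call $t$ good if \eqref{GL} holds at $t$, $m(t)\le\Lambda$, and the mean of $m$ over every subinterval of $[0,T]$ containing $t$ is at most $\Lambda$. By the maximal inequality, the remaining times have measure at most $C\Lambda^{-2}$.

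Put $\beta=1.01$ and
\[
\rho_i=\exp(-K\beta^i)\quad(i\ge0),\qquad
\ell_i=\log\frac{\rho_{i-2}}{\rho_{i-1}}=\frac{K\beta^{i-2}}{100}\quad(i\ge2).
\]
We require $K\ge100$, $8\rho_0\le R_*$ and $\ep\le\min(\Lambda^{-2},\rho_1)$. For $i\ge2$ let $\tau_i$ be the integer power of $2$ in $[\rho_i^{8/5},2\rho_i^{8/5})$. Since $\rho_{i-2}\le\rho_i^{0.98}$, we have
\begin{equation}\label{exps}
\rho_{i-2}^{5/3}+\rho_{i-2}\tau_i^{2/5}\le2\tau_i\rho_i^{1/50},\qquad\tau_i\rho_i^{-3/2}\le2\rho_i^{1/10}.
\end{equation}

For $s_0\in[0,1)$ set
\[
U_i=\tau_i\sum_{t\in(s_0+\tau_i\mathbb Z)\cap[0,T]}\|u(t)\|_6 .
\]
The integral of $U_i$ with respect to $s_0$ equals $\int_0^T\|u\|_6\dd t$. Hence we can fix $s_0$ so that
\begin{equation}\label{shift}
\sum_{i\ge2}\rho_i^{1/50}U_i\le C\sum_{i\ge2}\rho_i^{1/50}.
\end{equation}
The grids $s_0+\tau_i\mathbb Z$ are nested. Let $J$ be the union of the half-open intervals of the grid $i=2$ that lie in $[0,T]$. Let $\mathcal I_i$ be the partition of $J$ by the $i$th grid, and let $\mathcal T$ be the set of good times in $J$. Then
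\begin{equation}\label{badtimes}
|[0,T]\setminus\mathcal T|\le C\Lambda^{-2}+2\tau_2 .
\end{equation}

Convolve \eqref{dir} with $\eta_r$ and write $u\cdot\nabla d=\sum_k\partial_k(u^kd)$. Since $\|\eta_r\|_2+\|\nabla\eta_r\|_{6/5}\le Cr^{-3/2}$, we get $|\partial_tq_r|\le Cr^{-3/2}m(t)$ on $Q$. Suppose that $I\in\mathcal I_i$ contains a good time. Then, by \eqref{exps} and for $K$ large,
\begin{equation}\label{frozen}
|q_r(t,x)-q_r(t',x)|\le C\Lambda\rho_i^{1/10}\le\frac\alpha2
\qquad(t,t'\in I,\ x\in Q,\ \rho_i\le r\le\rho_{i-1}).
\end{equation}

{\bf Step 2}. The cut-off function.

If $I\in\mathcal I_i$ contains a good time, choose one, call it $t_I$, and set
\[
S_I=\big\{x\in Q:\ q_r(t_I,x)\ge\alpha/2\text{ for some }r\in[\rho_i,\rho_{i-1}]\text{ with }r\ge\kappa\ep\big\}.
\]
Otherwise set $S_I=\emptyset$. Only finitely many of these compact sets are nonempty. Proposition \ref{director}(iv) gives, for all $x\in\R^3$ and $\sigma>0$,
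\begin{equation}\label{thinI}
|N_s(S_I)\cap B_\sigma(x)|\le C_*s^2\min(\sigma,1)\qquad(\rho_{i-1}\le s\le8\rho_{i-2}).
\end{equation}
Define
\[
\delta_I=\max\big(\dist(\cdot,S_I),\rho_{i-1}\big),\qquad
\chi_I=\frac1{\ell_i}\log_+\frac{\rho_{i-2}}{\delta_I},
\]
with $\chi_I=0$ if $S_I$ is empty. Thus $0\le\chi_I\le1$, with $\chi_I=1$ on $S_I$ and $\chi_I=0$ outside $N_{\rho_{i-2}}(S_I)$. Also $|\nabla\chi_I|\le(\ell_i\delta_I)^{-1}$.

Let $\chi_i(t,\cdot)=\chi_I$ for $t\in I\in\mathcal I_i$, and $\chi_i(t,\cdot)=0$ for $t\notin J$. Set
\begin{equation}\label{chi}
\chi=1-\prod_{i\ge2}(1-\chi_i)=\sum_{i\ge2}\chi_i\prod_{2\le k<i}(1-\chi_k).
\end{equation}
By \eqref{thinI}, the space-time measure of $\{\chi\ne0\}$ satisfies
\begin{equation}\label{supp}
|\{\chi\ne0\}|\le C_*\sum_{i\ge0}\rho_i^2 .
\end{equation}

Let $\mathcal G=\{(t,x)\in\mathcal T\times Q:\chi(t,x)<1\}$. If $(t,x)\in\mathcal G$, then $x\notin S_I$ for each interval $I$ containing $t$. By \eqref{frozen}, $q_r(t,x)\le\alpha$ for $\kappa\ep\le r\le\rho_1$. By Proposition \ref{director}(iii), $q_r(t,x)\le2\alpha$ for all $r\le\rho_1$. Integrating Proposition \ref{director}(ii) in time therefore yields
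\begin{equation}\label{equi}
\iint_{\mathcal G}\big(|\nabla d|-C/\rho_1\big)_+^2\dd x\dd t\le C\alpha^{1/2}.
\end{equation}

{\bf Step 3}. The force on the concentration set. We claim that
\begin{equation}\label{small}
\Big|\int_0^T\!\!\int_\D\chi f\cdot\varphi\dd x\dd t\Big|\le C_*K^{-1/2}.
\end{equation}

Fix $I=[t_1,t_2)\in\mathcal I_i$ with $S_I\ne\emptyset$, and write $R=\rho_{i-2}$. Because the grids are nested,
\[
\psi_I=\varphi\,\chi_i\prod_{2\le k<i}(1-\chi_k)
\]
does not depend on $t\in I$. The numbers $(\ell_k\rho_{k-1})^{-1}$ at least double when $k$ increases by one. Hence
\[
\sum_{2\le k<i}|\nabla\chi_k|\le\sum_{2\le k<i}\frac1{\ell_k\rho_{k-1}}\le\frac3{\ell_iR}.
\]
On the support of $\psi_I$ we have $\delta_I\le R\le1/\ell_i$. It follows that
\begin{equation}\label{psi}
|\psi_I|\le C,\qquad|\nabla\psi_I|\le\frac C{\ell_i\delta_I},\qquad\psi_I=0\text{ outside }N_R(S_I).
\end{equation}

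Introduce the time primitives
\[
F=\int_I(f-u\cdot\nabla u)\dd t,\qquad G_0=-\int_I\big(\cA(d)\nabla u+\cB(d)^*\mu\big)\dd t,
\]
extended by zero to $\R^3$, and put
\[
\Pi=\Delta^{-1}\dv F,\qquad G=G_0-(\Delta^{-1}\dv\dv G_0)\,\mathrm{Id}.
\]
Then $\dv\dv G=0$ and $\|F\|_1+\|G\|_2\le C\int_Im\dd t$. Let $w=(u-M)(t_2)-(u-M)(t_1)$. By \eqref{mom}, the distribution
\[
g_0=F-\nabla\Pi-\dv G-w
\]
is curl-free in $\D$. It is also divergence-free, hence harmonic. On $N_{R_0}(Q)$ it equals $g_0*\eta_{R_0}$, so $|g_0|\le C$ there. (Such a separation of the harmonic part of the pressure is used in \cite{Wolf}.)

Thus $F=\nabla\Pi+\dv G+g$ in $\D$, with $g=g_0+w$. We have $|N_{8R}(S_I)|\le C_*R^2$ and $\|M(t_2)-M(t_1)\|_2\le Z\tau_i^{2/5}$. H\"older's inequality and \eqref{exps} give
\begin{align*}
\|g\|_{L^1(N_{8R}(S_I))}&\le C_*R^{5/3}\big(1+\|u(t_1)\|_6+\|u(t_2)\|_6\big)+C_*R\tau_i^{2/5}\\
&\le C_*\tau_i\rho_i^{1/50}\big(1+\|u(t_1)\|_6+\|u(t_2)\|_6\big).
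\end{align*}
By \eqref{thinI} and \eqref{psi}, Proposition \ref{stokes} applies with $r=\rho_{i-1}$ and yields
\[
\Big|\int F\cdot\psi_I\dd x\Big|\le C_*\ell_i^{-1/2}\int_Im\dd t+C_*\tau_i\rho_i^{1/50}\big(1+\|u(t_1)\|_6+\|u(t_2)\|_6\big).
\]
The convective part of $F$ contributes at most
\[
\int_I\|u\|_6\|\nabla u\|_2\|\psi_I\|_3\dd t\le C_*R^{2/3}\int_Im^2\dd t\le C_*\rho_i^{1/50}\int_Im^2\dd t .
\]
Now sum over $I$ and $i$, using \eqref{chi}. The left-hand side of \eqref{small} is at most
\[
C_*\sum_{i\ge2}\Big(\ell_i^{-1/2}+\rho_i^{1/50}(1+U_i)\Big).
\]
Since $\rho_i^{1/50}\le C\ell_i^{-1/2}$ and $\ell_i=K\beta^{i-2}/100$, estimate \eqref{small} follows from \eqref{shift}.

{\bf Step 4}. Conclusion.

We restore the index $n$, writing $\chi^n$ and $\mathcal G^n$. For $z\in H^1(\R^3)$ with compact support and $\Delta z\in L^1$, the identity $z=e^{s\Delta}z-\int_0^se^{s'\Delta}\Delta z\dd s'$ gives
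\[
\|\nabla z\|_1\le C\big(s^{-1/2}\|z\|_1+s^{1/2}\|\Delta z\|_1\big)\qquad(s>0).
\]
Take $z=\zeta(d_n-d_{n'})$ and use Proposition \ref{director}(i). It follows that $\nabla d_n\to\nabla d$ in $L^1((0,T)\times Q)$. Next,
\[
|\nabla d_n-\nabla d|\le\min\big(|\nabla d_n-\nabla d|,\,|\nabla d|+C/\rho_1\big)+\big(|\nabla d_n|-C/\rho_1\big)_+ .
\]
For fixed $K$, the first term tends to zero in $L^2((0,T)\times Q)$ by dominated convergence. Hence \eqref{equi} gives
\begin{equation}\label{almost}
\limsup_{n\to\infty}\|\nabla d_n-\nabla d\|_{L^2(\mathcal G^n)}\le C\alpha^{1/4}.
\end{equation}

Decompose
\begin{align*}
\mu_n\cdot(\varphi\cdot\nabla d_n)-\mu\cdot(\varphi\cdot\nabla d)={}&-\chi^nf_n\cdot\varphi+(1-\chi^n)\,\mu_n\cdot\big(\varphi\cdot\nabla(d_n-d)\big)\\
&-\chi^n\mu_n\cdot(\varphi\cdot\nabla d)+(\mu_n-\mu)\cdot(\varphi\cdot\nabla d),
\end{align*}
and integrate over $(0,T)\times\D$. We estimate the first term by \eqref{small}. For the second we use \eqref{almost} at good times in $J$, and \eqref{badtimes} together with the $L^2_tL^1$ bound at the other times. For the third we use \eqref{supp}. The fourth tends to zero. So the upper limit of the absolute value of the integral is at most
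\[
C_*K^{-1/2}+C\big(\alpha^{1/4}+\Lambda^{-1}+\tau_2^{1/2}\big)+C\sup\Big\{\|\nabla d\|_{L^2(E)}:|E|\le C_*\sum_{i\ge0}\rho_i^2\Big\}.
\]
Let $K\to\infty$ first, and then let $\alpha\to0$ and $\Lambda\to\infty$.
\end{proof}

\medskip
{\bf Part 5. The identification of the limit.}

Return to the sequences of Part 3. Independence of the increments of $\W_n$ from the past is preserved in the limit. Hence $\W$ is a cylindrical Wiener process for the augmented filtration generated by $(u,d,\mathcal V,M,\W)$.

Let $h_n=P_nh(u_n,d_n)$ in case (a) and $h_n=h(u_n,d_n)$ in case (b). By ${\bf A}_1$ and \eqref{conv}, almost surely
\[
h_n\to h(u,d)\ \text{in }L^4_tL_2(\mathfrak U;\mathrm H),\qquad h_n^*u_n\to h(u,d)^*u\ \text{in }L^2_t\mathfrak U .
\]
Lemma \ref{stoch} shows that $M=\int_0^\cdot h(u,d)\dd\W$, and that $X_n\to X$ in $L^2(0,T)$ in probability.

The coefficients $\cA(d_n)$ and $\cB(d_n)$ are bounded and converge in measure. Thus \eqref{conv} suffices to pass to the limit in \eqref{dir}, and in all terms of \eqref{mom} except $(\mu_n,\varphi\cdot\nabla d_n)$.

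In case (a), $\Delta d_n$ is almost surely bounded in $L^2_tL^2$, and \eqref{GL} passes to the limit. Since
\[
\|\nabla(d_n-d)\|_2^2=-(\Delta(d_n-d),d_n-d),
\]
the gradients converge strongly in $L^2_tL^2$. This gives \eqref{mom} for eigenfunctions of $A$, and then for all $\varphi\in D(A)$ by density.

In case (b), Proposition \ref{force} on $[0,t]$ gives \eqref{mom}. The energy bound gives $|d|=1$, and then $\mu\cdot d=0$ by \eqref{dir} and ${\bf A}_3$. To identify $\mu$ we use the argument of Chen \cite{Chen}. The identity $d_n\times\mu_n=\sum_k\partial_k(d_n\times\partial_kd_n)$ passes to the limit. Testing the limit with $d\times\xi$, where $\xi\in C_c^\infty(\D;\R^3)$, we obtain for almost every $t$
\[
(\mu,\xi)=-(\nabla d,\nabla\xi)+\int_\D|\nabla d|^2\,d\cdot\xi\dd x .
\]
This is item 2 of Definition \ref{def}.

In both cases the left-hand side of \eqref{en} is lower semicontinuous under \eqref{conv}. For the viscous term this follows from
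\[
a(d_n;u_n,u_n)\ge2a(d_n;u,u_n)-a(d_n;u,u).
\]
So, almost surely, \eqref{en} holds for almost all $t$. It extends to all $t$ because $X$ is continuous and $(u,d)$ is weakly continuous.

Case (a) thus produces $\ep$-solutions, and case (b) produces a global martingale weak solution. If $h\equiv0$, the approximations are deterministic, and all the laws above can be taken to be Dirac masses in $(u,d)$. Theorem \ref{main} is proved. \qed

\section{Weak-strong uniqueness}

\subsection{Comparison with classical solutions}

\begin{theorem}\label{ws}
Assume ${\bf A}_2$, ${\bf A}_3$ and $h\equiv0$. Let $(v,b)\in C^3([0,T]\times\overline\D)$ solve \eqref{EL}--\eqref{data}. Then every solution $(u,d)$ in the sense of Definition \ref{def} with the same data equals $(v,b)$ on $[0,T]$.
\end{theorem}

\begin{proof}
Put $\bar\mu=\Delta b+|\nabla b|^2b$, $w=u-v$ and $z=d-b$. Both $z$ and $\partial_tb$ vanish on $\partial\D$. Hence
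\begin{align*}
\frac{\mathrm d}{\mathrm dt}(\nabla d,\nabla b)&=-(\partial_td,\Delta b)+(\nabla d,\nabla\partial_tb)\\
&=-(\mu-\cL_ud,\bar\mu)-(\mu,\bar\mu-\cL_vb)+\mathcal R_1,
\end{align*}
where $\mathcal R_1=\int_\D(|\nabla b|^2\,b\cdot\partial_td+|\nabla d|^2\,d\cdot\partial_tb)\dd x$. Since $b\cdot d=1-\frac12|z|^2$ and $b\cdot\partial_tb=0$,
\[
\mathcal R_1=\int_\D\Big[\big(2\nabla b:\nabla z+|\nabla z|^2\big)\,z\cdot\partial_tb-|\nabla b|^2\,z\cdot\partial_tz\Big]\dd x .
\]
Test \eqref{mom} with $v$, and test the equation for $v$ with $u$. Subtract these identities and the one above from the sum of \eqref{en} and the energy equality for $(v,b)$. For $Y=\frac12\|w\|_2^2+\frac12\|\nabla z\|_2^2$ this gives
\[
Y(t)+\int_0^t\big[a(d;w,w)+\|\mu-\bar\mu\|_2^2\big]\dd s\le-\int_0^t(\mathcal R_1+\mathcal R_2)\dd s,
\]
where
\begin{align*}
\mathcal R_2={}&(w\cdot\nabla v,w)+a(d;v,w)-a(b;v,w)\\
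&+(\cL_wd-\cL_wb,\bar\mu)-(\cL_vd-\cL_vb,\mu-\bar\mu).
\end{align*}
We have $|z|\le2$ and the pointwise bounds
\begin{gather*}
|\cL_wd-\cL_wb|\le|w||\nabla z|+C|z||\nabla w|,\qquad|\cL_vd-\cL_vb|\le C(|z|+|\nabla z|),\\
|\partial_tz|\le|\mu-\bar\mu|+C\big(|w|+|\nabla w|+|z|+|\nabla z|+|w||\nabla z|\big).
\end{gather*}
The inequalities of Young and Poincar\'e therefore yield
\[
|\mathcal R_1|+|\mathcal R_2|\le\tfrac\nu2\|\nabla w\|_2^2+\|\mu-\bar\mu\|_2^2+CY .
\]
By Gronwall's inequality, $Y\equiv0$.
\end{proof}

\subsection{Comparison with the stress formulation}

\begin{proposition}
Let $(u,d)$ be a limit of $\ep_n$-solutions as in Theorem \ref{main}. Almost surely, for almost every $t$, there is a relatively closed set $\Sigma_t\subset\D$ of finite one-dimensional Hausdorff measure such that $d(t)\in H^2_{loc}(\D\setminus\Sigma_t)$. In particular \eqref{two} holds in $\D\setminus\Sigma_t$.
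\end{proposition}

\begin{proof}
Fix a path for which \eqref{conv} holds. By Fatou's lemma, for almost every $t$ there are a number $\Lambda$ and a subsequence with $\|\mu_n(t)\|_2\le\Lambda$. We may assume that $e_{\ep_n}(d_n(t))\dd x$ converges weakly to a finite measure $\mathfrak m\ge e_0(d(t))\dd x$. By \eqref{mono} below,
\[
\vartheta(x,r)=\big(r^{-1}\mathfrak m(\overline{B_r(x)})\big)^{1/2}+\Lambda\sqrt{2r}
\]
is nondecreasing in $r$. It is also upper semicontinuous in $x$. For $\gamma>0$ the set $\Sigma_t=\{x:\inf_r\vartheta(x,r)\ge\gamma\}$ is therefore relatively closed. By Vitali's covering lemma its length is at most $C\gamma^{-2}\mathfrak m(\D)$.

Near any other point, $r^{-1}\int_{B_r(y)}|\nabla d|^2\le2\gamma^2$ for all small balls. Moreover
\[
-\Delta d^k=\sum_l(d^k\nabla d^l-d^l\nabla d^k)\cdot\nabla d^l-\mu^k .
\]
If $\gamma$ is small, Lemma \ref{reg} gives $\nabla d\in L^4$ near that point. Hence $\Delta d\in L^2$ there.
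\end{proof}

\section{Appendix}

We collect the known results used in the proofs.

\begin{lemma}[\cite{CLMS}, with the maximal characterization of the Hardy space in \cite{FS}]\label{hardy}
For $\Psi\in C_c^\infty(\R^3)$ and $v,w\in H^1(\R^3)$,
\[
\Big\|\sup_{s>0}|\Psi_s*(\nabla v\times\nabla w)|\Big\|_1\le C_\Psi\|\nabla v\|_2\|\nabla w\|_2 .
\]
\end{lemma}

\begin{lemma}[\cite{MZ}]\label{trace}
Let $\mathfrak m$ be a positive Radon measure on $\R^3$ with $\mathfrak m(B_\sigma(x))\le C_1\sigma^2$ for all balls. Then $\int|w|\dd\mathfrak m\le CC_1\|\nabla w\|_1$ for every compactly supported Lipschitz function $w$.
\end{lemma}

\begin{lemma}[Bogovski\u\i; see {\cite[Theorem III.3.1]{Galdi}}]\label{bog}
Let $B\subset\R^3$ be a ball, and let $k\in L^4(B)$ have mean zero. There is $\xi\in W_0^{1,4}(B;\R^3)$ with $\dv\xi=k$ and $\|\nabla\xi\|_4\le C\|k\|_4$, where $C$ is an absolute constant.
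\end{lemma}

\begin{lemma}[{\cite[Lemma 2.1]{DGT}}]\label{stoch}
Let $\W_n,\W$ be cylindrical Wiener processes on one probability space, each with its own filtration. Let $G_n,G$ be predictable for the respective filtrations, and let $X$ be a separable Hilbert space. Suppose that $\W_n\to\W$ in $C_t\mathfrak U_0$ and $G_n\to G$ in $L^2_tL_2(\mathfrak U;X)$, both in probability. Then $\int_0^\cdot G_n\dd\W_n\to\int_0^\cdot G\dd\W$ in $L^2_tX$ in probability.
\end{lemma}

\begin{lemma}[\cite{Sharp}]\label{reg}
There is $\gamma_0>0$ with the following property. Let $B\subset\R^3$ be a ball, and let $d\in H^1(B;\R^3)$ solve $-\Delta d=O\cdot\nabla d+g$, where $g\in L^2$ and $O$ is an antisymmetric matrix of vector fields. If
\[
\sup_{y,r}\frac1r\int_{B_r(y)\cap B}\big(|O|^2+|\nabla d|^2\big)\dd x\le\gamma_0,
\]
then $\nabla d\in L^4_{loc}(B)$.
\end{lemma}

\section{Auxiliary results}

This section proves the two time-independent estimates used in Part 4. The first locates the concentration of elastic energy. It combines the monotonicity formula, used for this problem in \cite{LW}, with a Hardy space estimate of the kind used for energy quantization by Lin and Rivi\`ere \cite{LR}. The pointwise interpolation in its proof is in the style of \cite{Str}.

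Let $Q\subset\D$ be compact, and set $R_0=\frac14\min(1,\dist(Q,\partial\D))$. Fix $\zeta\in C_c^\infty(\D;[0,1])$ with $\zeta=1$ on $N_{R_0}(Q)$.

\begin{proposition}\label{director}
Let $0<\ep\le R_0$ and $0<\alpha\le\frac14$. Let $d\in H^1(\D;\R^3)$ satisfy $|d|\le1$ and $\int_\D e_\ep(d)\le Z$, and suppose that the field $\mu$ in \eqref{GL} belongs to $L^2$. With $C=C(Z,Q,\D)$ the following hold.\\
{\rm(i)} $\|\Delta(\zeta d)\|_1\le C(1+\|\mu\|_2)$.\\
{\rm(ii)} For $0<\rho\le R_0$ and $E=\{x\in Q:q_r(x)\le2\alpha\text{ for all }r\le\rho\}$,
\[
\int_E\big(|\nabla d|-C/\rho\big)_+^2\dd x\le C\alpha^{1/2}(1+\|\mu\|_2).
\]
Suppose in addition that $\|\mu\|_2\le\Lambda$ and $\ep\le\Lambda^{-2}$. There are $\kappa\in(0,1)$, $R_*\in(0,R_0]$ and $C_*$, depending only on $\alpha,\Lambda,Z,Q,\D$, with the following properties.\\
{\rm(iii)} $q_r\le q_{\kappa\ep}+\alpha$ on $Q$ for $r\le\kappa\ep$.\\
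{\rm(iv)} Let $S\subset Q$, and suppose that each $y\in S$ satisfies $q_r(y)\ge\alpha/2$ for some $r\in[\kappa\ep,\rho]$. Then
\[
|N_s(S)\cap B_\sigma(x)|\le C_*s^2\min(\sigma,1)\qquad(\rho\le s\le R_*,\ \sigma>0,\ x\in\R^3).
\]
\end{proposition}

\begin{proof}
Since $\Delta d\in L^2$, the map $d$ belongs to $H^2_{loc}$ and is continuous.

(i) The function $q=1-|d|^2\ge0$ satisfies
\[
-\tfrac12\Delta q+\ep^{-2}q|d|^2=|\nabla d|^2+d\cdot\mu .
\]
Testing with $\zeta$ bounds $\int\zeta\ep^{-2}q|d|^2$ by $C(1+\|\mu\|_2)$. As $q=q|d|^2+q^2$, the same bound holds for $\int\zeta\ep^{-2}q$. Hence it holds for $\|\zeta\Delta d\|_1$ and for $\|\zeta\Delta q\|_1$, and (i) follows. Testing $\Delta q$ with $\zeta\min(q,2\alpha)$ also gives
\begin{equation}\label{radial}
\int_{\{q\le2\alpha\}}\zeta|\nabla q|^2\dd x\le2\alpha\big(\|\zeta\Delta q\|_1+\|\nabla\zeta\cdot\nabla q\|_1\big)\le C\alpha(1+\|\mu\|_2).
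\end{equation}

(ii) Put $D=\zeta d$, and for $k<l$ let
\[
j=j^{kl}=D^k\nabla D^l-D^l\nabla D^k=\zeta^2(d^k\nabla d^l-d^l\nabla d^k).
\]
Since $d^k\Delta d^l-d^l\Delta d^k=d^k\mu^l-d^l\mu^k$, we have
\[
\|\dv j\|_2\le C(1+\|\mu\|_2),\qquad\curl j=2\nabla D^k\times\nabla D^l .
\]
Because $\eta$ is radial, $x\eta=-\nabla\Psi$ for some $\Psi\in C_c^\infty(B_1)$, and $\partial_s\eta_s=s\Delta(\Psi_s)$. Using $\Delta j=\nabla\dv j-\curl\curl j$, we find
\[
|\partial_s(j*\eta_s)|\le\Xi:=C\sum_{i=1}^3\sup_{s>0}\big(|(\partial_i\Psi)_s*\dv j|+|(\partial_i\Psi)_s*\curl j|\big).
\]
The maximal theorem and Lemma \ref{hardy} give $\|\Xi\|_{L^1(Q)}\le C(1+\|\mu\|_2)$. For almost every $x$ and all $r>0$,
\begin{equation}\label{pointwise}
|j(x)|\le|j*\eta_r(x)|+r\,\Xi(x).
\end{equation}

Let $x\in E$, $r\le\rho$ and $\bar d=d*\eta_r(x)$. By \eqref{var},
\[
|d-\bar d|^2*\eta_r(x)\le2\alpha,\qquad|d-\bar d|^3*\eta_r(x)\le4\alpha .
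\]
The first bound and $|\nabla\eta|^2\le C\eta$ imply $|\nabla d*\eta_r(x)|\le C\alpha^{1/2}/r$. Write $d=\bar d+(d-\bar d)$ in the undifferentiated factors of $j$. H\"older's inequality then gives
\[
|j*\eta_r(x)|\le C\alpha^{1/2}r^{-1}+C\alpha^{1/3}\,\Upsilon(x),\qquad
\Upsilon=\sup_{s>0}\big(|\nabla D|^{3/2}*\eta_s\big)^{2/3}.
\]
Here $\|\Upsilon\|_2\le C$ by the maximal theorem in $L^{4/3}$. Choosing $r=\min(\rho,\alpha^{1/4}\Xi(x)^{-1/2})$ in \eqref{pointwise}, we obtain
\[
|j|\le C\big(\rho^{-1}+\alpha^{1/4}\Xi^{1/2}+\alpha^{1/3}\Upsilon\big)\qquad\text{a.e. on }E .
\]
On $E$ we also have $q\le2\alpha\le\frac12$, and so
\[
\tfrac12|\nabla d|^2\le|d|^2|\nabla d|^2=\sum_{k<l}|j^{kl}|^2+\tfrac14|\nabla q|^2 .
\]
These two bounds and \eqref{radial} prove (ii).

(iii) For $x\in Q$, the map $\tilde d(y)=d(x+\ep y)$ satisfies $|\tilde d|\le1$ and
\[
\|\Delta\tilde d\|_{L^2(B_2)}\le C+\ep^{1/2}\Lambda\le C+1 .
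\]
Interior regularity bounds $\tilde d$ in $H^2(B_1)\subset C^{1/2}(B_1)$ by an absolute constant. Hence $|q_r(x)-q(x)|\le C\kappa^{1/2}$ for $r\le\kappa\ep$. It suffices to take for $\kappa$ a small multiple of $\alpha^2$.

(iv) The tensor $\mathsf T=e_\ep(d)\,\mathrm{Id}-\nabla d\odot\nabla d$ satisfies
\[
\dv\mathsf T=-(\nabla d)^\top\mu,\qquad\operatorname{tr}\mathsf T\ge e_\ep(d),\qquad\mathsf T\le e_\ep(d)\,\mathrm{Id}.
\]
Let $B_r(y)\subset\D$ and $\Theta(y,r)=r^{-1}\int_{B_r(y)}e_\ep(d)$. Integrating $\dv(\mathsf T(x-y))$ over $B_r(y)$ gives, for almost every $r$,
\[
r^2\partial_r\Theta=r\int_{\partial B_r(y)}e_\ep(d)-\int_{B_r(y)}e_\ep(d)\ge-r\sqrt{2r\Theta}\,\|\mu\|_2 .
\]
Consequently
\begin{equation}\label{mono}
r\longmapsto\Theta(y,r)^{1/2}+\Lambda\sqrt{2r}\quad\text{is nondecreasing.}
\end{equation}
In particular
\begin{equation}\label{upper}
\int_{B_\sigma(y)\cap\D}e_\ep(d)\dd x\le C_*\min(\sigma,1)\qquad(y\in Q,\ \sigma>0).
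\end{equation}

Let $y\in S$, with $r$ as in the hypothesis. By \eqref{var} and the inequalities of Cauchy--Schwarz and Poincar\'e,
\[
\frac\alpha2\le C\frac\ep r\,\Theta(y,r)^{1/2}+C\,\Theta(y,r).
\]
Since $\ep/r\le1/\kappa$, we get $\Theta(y,r)\ge4c_*$ for some $c_*=c_*(\alpha)>0$. Choose $R_*\le R_0$ with $2R_*\Lambda^2\le c_*$. Then \eqref{mono} gives $\Theta(y,s)\ge c_*$ for $\rho\le s\le R_*$.

The assertion is trivial for $\sigma<s$. For $\sigma\ge s$, take a maximal family of disjoint balls $B_s(y_k)$ with centers in $S\cap B_{2\sigma}(x)$. Each carries energy at least $c_*s$, and all lie in $B_{5\sigma}(y_1)$. By \eqref{upper} their number is at most $C_*\min(\sigma,1)/s$. The balls $B_{3s}(y_k)$ cover $N_s(S)\cap B_\sigma(x)$, which proves (iv).
\end{proof}

The second result bounds the net force on a thin set. The test field need not be divergence-free, so the pressure has to be estimated.

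\begin{proposition}\label{stokes}
Let $0<r<R\le\frac18$ with $\ell=\log(R/r)\ge1$. Let $S\subset\R^3$ be compact and nonempty. Write $N_s=N_s(S)$ and $\delta=\max(\dist(\cdot,S),r)$, and suppose that
\begin{equation}\label{thin}
|N_s\cap B_\sigma(x)|\le C_1s^2\min(\sigma,1)\qquad(r\le s\le8R,\ \sigma>0,\ x\in\R^3).
\end{equation}
Let $F\in L^1(\R^3;\R^3)$ and $\Pi=\Delta^{-1}\dv F$. Suppose that
\begin{equation}\label{St}
F=\nabla\Pi+\dv G+g\quad\text{in }N_{8R},
\end{equation}
with $G\in L^2$ and $g\in L^1(N_{8R})$. Let $\psi$ be a Lipschitz field vanishing outside $N_R$, with $|\psi|\le1$ and $|\nabla\psi|\le(\ell\delta)^{-1}$. Then
\[
\Big|\int F\cdot\psi\dd x\Big|\le C\Big(\ell^{-1}\|F\|_1+\ell^{-1/2}\|G\|_2+\|g\|_{L^1(N_{8R})}\Big),
\]
where $C$ depends only on $C_1$.
\end{proposition}

\begin{proof}
We first record three consequences of \eqref{thin}. For every ball $B_\sigma$ and every $y\in\R^3$,
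\begin{align}
\int_{N_{8R}}\delta^{-2}\dd x&=\int_r^\infty2s^{-3}|N_{\min(s,8R)}|\dd s\le C\ell,\label{c1}\\
\int_{N_{8R}\cap B_\sigma}\delta^{-1}\dd x&\le C\int_0^\infty s^{-2}\min(s^2\sigma,\sigma^3)\dd s\le C\sigma^2,\label{c2}\\
\int_{N_{8R}}|x-y|^{-2}\dd x&\le C\int_0^\infty\sigma^{-3}\min(R^2\sigma,\sigma^3)\dd\sigma\le CR.\label{c3}
\end{align}
Since $|\Pi|\le C|x|^{-2}*|F|$, we have $\Pi\in L^{4/3}_{loc}$, and \eqref{c3} gives
\begin{equation}\label{outer}
\frac1R\int_{N_{8R}}|\Pi|\dd x\le C\|F\|_1 .
\end{equation}

Testing \eqref{St} with $\psi$ and using \eqref{c1}, we obtain
\[
\Big|\int F\cdot\psi\dd x\Big|\le\frac C\ell\int_{N_R}\frac{|\Pi|}\delta\dd x+C\ell^{-1/2}\|G\|_2+\|g\|_{L^1(N_R)} .
\]
It therefore suffices to prove the Hardy inequality
\begin{equation}\label{Hardy}
\int_{N_R}\frac{|\Pi|}\delta\dd x\le C\mathcal X,\qquad\mathcal X:=\|F\|_1+\ell^{1/2}\|G\|_2+\|g\|_{L^1(N_{8R})}.
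\end{equation}

For $x\in N_{4R}$ let $B^x$ be the ball with center $x$ and radius $\delta(x)/4$. It lies in $N_{5R}$. Since $\delta$ is $1$-Lipschitz, $\delta(y)$ is comparable to $\delta(x)$ for $y\in B^x$. Moreover $y\in B^x$ whenever $|x-y|<\delta(y)/5$. By Fubini's theorem, for $k\ge0$,
\begin{equation}\label{fub}
\int_{N_R}k\dd x\le C\int_{N_{2R}}\langle k\rangle_{B^x}\dd x,\qquad
\int_{N_{4R}}\langle k\rangle_{B^x}\dd x\le C\int_{N_{8R}}k\dd x .
\end{equation}

Set
\[
\omega(x)=\delta(x)^{-1}\big\langle|\Pi-\langle\Pi\rangle_{B^x}|\big\rangle_{B^x}.
\]
Apply Lemma \ref{bog} on $B^x$ to the function $\operatorname{sgn}(\Pi-\langle\Pi\rangle_{B^x})$ minus its mean. By the inequalities of Morrey and H\"older, the resulting field satisfies $\|\xi\|_\infty\le C\delta(x)$ and $\|\nabla\xi\|_2\le C\delta(x)^{3/2}$. Testing \eqref{St} with $\xi$ gives
\[
\omega(x)\le C\big\langle|F|+|g|\big\rangle_{B^x}+C\delta(x)^{-1}\big\langle|G|^2\big\rangle_{B^x}^{1/2}.
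\]
By \eqref{fub}, \eqref{c1} and the Cauchy--Schwarz inequality,
\begin{equation}\label{omega}
\int_{N_{4R}}\omega\dd x\le C\mathcal X .
\end{equation}

Now smooth the pressure at the scale $\delta$:
\[
\widetilde\Pi(x)=\int\Pi(y)\,\eta_{\delta(x)/4}(x-y)\dd y .
\]
The kernel has integral one in $y$ and is supported in $B^x$. It is bounded by $C\delta(x)^{-3}$, and its gradient in $x$ is bounded by $C\delta(x)^{-4}$. Hence $\widetilde\Pi$ is locally Lipschitz, and almost everywhere in $N_{4R}$
\[
|\widetilde\Pi(x)|\le C\langle|\Pi|\rangle_{B^x},\qquad
|\nabla\widetilde\Pi(x)|\le C\omega(x),\qquad
\langle|\Pi|\rangle_{B^x}\le|\widetilde\Pi(x)|+C\delta(x)\omega(x).
\]
Let $\theta$ be a Lipschitz function with $0\le\theta\le1$ and $|\nabla\theta|\le1/R$, equal to $1$ on $N_{2R}$ and to $0$ outside $N_{3R}$. By \eqref{c2}, Lemma \ref{trace} applies to $\mathfrak m=\delta^{-1}1_{N_{8R}}\dd x$ and $w=\theta\widetilde\Pi$. Together with \eqref{fub}, it yields
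\begin{align*}
\int_{N_R}\frac{|\Pi|}\delta\dd x&\le C\int_{N_{2R}}\Big(\frac{|\widetilde\Pi|}\delta+\omega\Big)\dd x
\le C\|\nabla(\theta\widetilde\Pi)\|_1+C\int_{N_{2R}}\omega\dd x\\
&\le C\int_{N_{4R}}\omega\dd x+\frac CR\int_{N_{8R}}|\Pi|\dd x .
\end{align*}
Estimates \eqref{omega} and \eqref{outer} give \eqref{Hardy}.
\end{proof}

\end{document}
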